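\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cut}{\mathfrak c}

\begin{document}

\title[Amenability of automorphism groups of subshifts]{On the amenability of automorphism groups of subshifts of polynomial complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how large the word complexity $p(n)$ of a $\Z$-subshift must be for its automorphism group to be non-amenable, and show that the critical exponent is $3$. If $\liminf p(n)/n^3=0$, then the automorphism group is amenable; this was previously known for $p(n)=o(n^2/\log n)$. Conversely, for every $\varepsilon>0$ we use semicocycles over an odometer to build a subshift with $p(n)=O(n^{3+\varepsilon})$ whose automorphism group is non-amenable and has no non-abelian free subgroup. This answers in the negative two questions of Cyr and Kra: zero entropy does not force the automorphism group to be amenable, and their version of the Tits alternative fails.
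\end{abstract}

\maketitle

\section{Introduction}

The automorphism group of a subshift is a countable group that depends only on the conjugacy class of the system. For a mixing shift of finite type with more than one point it is very large, and in particular it contains non-abelian free groups \cite{He69,BoLiRu88}. For an infinite minimal subshift of linear complexity it is virtually $\Z$ \cite{CyKr15,DoDuMaPe16}. One would like to know at which complexity the rigid behavior gives way to the flexible one. In this paper we answer this for the property of amenability.

Recall that the \textit{complexity} $p_X(n)$ of a subshift $X$ counts the words of length $n$ occurring in $X$, and that $X$ has \textit{zero entropy} when $p_X$ grows subexponentially. Cyr and Kra proved that $\Aut(X)$ is amenable if $X$ is minimal and $\log p_X(n)=o(n^\beta)$ for some $\beta<1/2$ \cite{CyKr16}. Without minimality, they obtained the same conclusion for $p_X(n)=o(n^2/\log^2 n)$ \cite{CyKr20}. Pavlov and Schmieding relaxed this to $p_X(n)=o(n^2/\log n)$ \cite[Theorem 1.4]{PaSc23}, which is the best bound we know of. These proofs rest on subexponential growth estimates, and such estimates are not available at quadratic complexity: Salo and Schraudner found a subshift with $p_X(n)=(n+1)^2$ whose automorphism group contains a free semigroup on two generators (see \cite{SaSc,CyKr20}).

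In the introduction of \cite{CyKr20}, Cyr and Kra put forward two statements as plausible. The first is that every subshift of zero entropy has an amenable automorphism group. The second, which is weaker, is a version of the Tits alternative: the automorphism group of such a subshift is amenable or contains a non-abelian free subgroup. They point out that they cannot rule out such an alternative even for arbitrary subshifts.

We now describe our results. We show that both statements are false, already for polynomial complexity. For every $\varepsilon>0$ there is a subshift with $p_X(n)=O(n^{3+\varepsilon})$ whose automorphism group is non-amenable and contains no non-abelian free subgroup (Theorem~\ref{thm:nonamenable}). The exponent $3$ cannot be lowered: every subshift with $\liminf p_X(n)/n^3=0$ has an amenable automorphism group (Theorem~\ref{thm:amenable}). The latter result covers all subshifts of quadratic complexity, and hence all substitutive subshifts, primitive or not (Corollary~\ref{cor:substitution}).

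The examples come from a method of G\'omez and Petite \cite{GoPe26}. They realize a subshift as a semicocycle extension of an odometer, and they control its automorphisms through the cardinality of the fibers over the discontinuity points. With a single discontinuity, each fundamental domain contains only one undetermined symbol, so the complexity is very low. Over non-abelian groups, they obtain in this way subshifts of linear complexity with non-amenable centralizer or normalizer. Over $\Z$ a single Toeplitz subshift cannot do this, since its automorphism group is abelian \cite{DoDuMaPe17}. We therefore let the semicocycle range over a Cantor family, and we add a marker that the automorphisms can move. The single discontinuity still gives the complexity bound (Proposition~\ref{prop:complexity}), and the fibers still control the whole group (Proposition~\ref{prop:types}). Similar families of Toeplitz sequences encode the Grigorchuk groups \cite{Ma15}, and moving a marker is a known way of turning elements of a topological full group into automorphisms \cite{SaSc,BaKaSa16}.

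Non-amenability is proved by renormalizing a spectral gap. Stretching the line by a factor $L$ divides the gap by about $L$, while taking $M$ independent copies multiplies it by about $M$. This alternation of a loss and a gain is in the spirit of gap amplification \cite{Di07} and of iterative constructions of expanders \cite{RoShWi06}. To get the loss $L$ rather than $L^2$, and so the optimal exponent, we use the detectability lemma of \cite{AhArLaVa09,AnArVi16}.

The amenability theorem starts from the descending chains of subshifts of Cyr and Kra \cite{CyKr20}, and from the observation of Frisch and Tamuz \cite{FrTa22} that, in zero entropy, an automorphism permutes most words of a suitable length. The new step is to draw the chain at random, with weights that vary slowly, as in the work of Juschenko and Monod \cite{JuMo13}. At scale $n$ the chain has about $p_X(n)/n$ terms, and each of them contributes about $1/n^2$ to the defect of invariance.

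Section~\ref{sec:prelim} fixes the notation and collects the facts on amenability that we need. Section~\ref{sec:amenable} treats subshifts of subcubic complexity. Section~\ref{sec:construction} contains the construction of the examples and the analysis of their automorphism groups. Section~\ref{sec:applications} draws the consequences.

\section{Preliminaries}\label{sec:prelim}

This section gathers the background on subshifts, spectral gaps and odometers.

\subsection{Subshifts and their automorphism groups}
Let $\Lambda$ be a finite alphabet and $\sigma$ the shift on $\Lambda^\Z$, given by $(\sigma x)_n=x_{n+1}$. A \textit{subshift} is a closed set $X\subseteq\Lambda^\Z$, possibly empty, with $\sigma X=X$. We write $\cL_n(X)$ for the set of words of length $n$ occurring in $X$, so that $p_X(n)=|\cL_n(X)|$.

The \textit{automorphism group} $\Aut(X)$ consists of the homeomorphisms of $X$ commuting with $\sigma$. We say that $\phi\in\Aut(X)$ has \textit{range} $r$ if both $(\phi x)_0$ and $(\phi^{-1}x)_0$ are functions of $x_{[-r,r]}$. By the Curtis--Hedlund--Lyndon theorem \cite{He69}, every automorphism has a range, so $\Aut(X)$ is countable.

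For a subshift $Y$ and a word $w$, let $Y(w)$ be the subshift formed by the points of $Y$ in which $w$ does not occur. Let $Y^*$ be the closure of the set of non-periodic points of $Y$. Note that $(Y^*)^*=Y^*$. The next lemma is essentially contained in \cite{CyKr20}; we give the short proof.

\begin{lemma}\label{lem:aperiodic}
Let $Y$ be a subshift.
\begin{enumerate}
\item The automorphisms of $Y$ that are trivial on $Y^*$ form a locally finite group.
\item If $Y=Y^*$ and $w$ is a word of $Y$, then $p_{Y(w)}(n)\le p_Y(n)-(n-|w|+1)$ for every $n\ge |w|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $y$ be a non-isolated point of period $q$. Take points different from $y$ converging to $y$, and shift each of them by a multiple of $q$ so that its disagreement with $y$ closest to the origin falls in $[0,q)$. An accumulation point $y'$ differs from $y$ and agrees with it on a half-line. Thus $y'$ is not periodic, and $y$ lies in its orbit closure. It follows that $Y\setminus Y^*$ consists of isolated periodic points.

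Consider finitely many automorphisms of range $r$ that are trivial on $Y^*$. The set $V=\{y\in Y: y_{[-r,r]}\notin\cL_{2r+1}(Y^*)\}$ is compact and disjoint from $Y^*$, hence it is a finite set of periodic points. The given automorphisms fix every point outside the finite set $\bigcup_n\sigma^nV$, so they generate a finite group.

(2) The word $w$ occurs in some non-periodic $y\in Y$. It suffices to find $n-|w|+1$ words of length $n$ in $y$ that contain $w$. If every window of length $n$ in $y$ contains $w$, the Morse--Hedlund theorem gives $n+1$ such words. Otherwise, up to symmetry, there is a window $I$ that contains $w$ while $I+1$ does not. For $0\le j\le n-|w|$, the last occurrence of $w$ in the window $I-j$ has offset $j$. These windows therefore carry distinct words.
\end{proof}

\subsection{Amenability and spectral gap}\label{subsec:gap}
We use the following standard criterion (see for instance \cite{JuMo13}). Suppose that a group $G$ acts on a set $\mathcal C$ with amenable stabilizers, and that there are unit vectors $\Xi_N\in\ell^2(\mathcal C)$ with $\langle g\Xi_N,\Xi_N\rangle\to1$ for every $g\in G$. Then $G$ is amenable.

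For a finite family $S$ of elements of a countable group $G$, set
\[
\kappa(S)=\inf\Big\{\max_{s\in S}\|s\xi-\xi\| : \xi\in\ell^2(G),\ \|\xi\|=1\Big\},
\]
where $G$ acts by the left regular representation. This number does not change if $G$ is replaced by $H=\langle S\rangle$. Indeed, if $t$ ranges over representatives of the right cosets of $H$, the function $h\mapsto(\sum_t|\xi(ht)|^2)^{1/2}$ on $H$ has the same norm as $\xi$, and no element of $S$ moves it by more than it moves $\xi$. By Reiter's criterion, $\kappa(S)>0$ if and only if $\langle S\rangle$ is non-amenable.

If $A$ is a finite group acting unitarily, $P_A=\frac1{|A|}\sum_{a\in A}a$ denotes the orthogonal projection onto the $A$-invariant vectors. For every vector $\xi$ we have
\begin{equation}\label{eq:projection}
\|\xi-P_A\xi\|\le\max_{a\in A}\|a\xi-\xi\|\le 2\|\xi-P_A\xi\|.
\end{equation}

We also need a special case of the detectability lemma \cite{AhArLaVa09,AnArVi16}.

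\begin{lemma}\label{lem:detect}
Let $L\ge3$, and let $(P_i)$ and $(P'_i)$, $i\in\Z/L\Z$, be two families of orthogonal projections of a Hilbert space. Assume that each family is commutative, and that $P_i$ commutes with $P'_j$ whenever $j\notin\{i-1,i\}$. Let $\eta$ be a unit vector fixed by all the $P_i$, and let $\zeta=\prod_jP'_j\,\eta$. Then
\[
\sum_i\|\zeta-P_i\zeta\|^2\le 2(1-\|\zeta\|^2).
\]
\end{lemma}
\begin{proof}
For $J\subseteq\Z/L\Z$, put $\eta_J=\prod_{j\in J}(1-P'_j)\prod_{j\notin J}P'_j\,\eta$. These vectors are pairwise orthogonal, their sum is $\eta$, and $\eta_\emptyset=\zeta$. The vector $\prod_{j\notin\{i-1,i\}}P'_j\,\eta=\sum_{J\subseteq\{i-1,i\}}\eta_J$ is fixed by $P_i$. Therefore
\[
\|\zeta-P_i\zeta\|^2\le\sum_{\emptyset\ne J\subseteq\{i-1,i\}}\|\eta_J\|^2 .
\]
Each non-empty $J$ appears for at most two values of $i$, and the lemma follows.
\end{proof}

\subsection{Odometers and semicocycles}
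For an integer $L\ge2$, the \textit{odometer} is the compact group $\Z_L=\varprojlim\Z/L^k\Z$ with the map $z\mapsto z+1$. We write its elements as $z=\sum_{k\ge0}z_kL^k$ with digits $0\le z_k<L$, and we view $\Z$ as a dense subgroup.

The only \textit{semicocycles} we need are locally constant maps $f\colon\Z_L\setminus\{0\}\to\Lambda$, which have at most one discontinuity point, namely $0$. For $z\notin\Z$, the sequence $(f(z+n))_{n\in\Z}$ is \textit{Toeplitz}: each of its coordinates is repeated periodically. In particular it is recurrent. We refer to \cite{FuKw20,GoPe26} for the general theory.

\section{Automorphism groups for subshifts of subcubic complexity}\label{sec:amenable}

The goal of this section is the following result, which needs no assumption of minimality or transitivity.

\begin{theorem}\label{thm:amenable}
Let $X$ be a subshift such that $\liminf_{n\to\infty}p_X(n)/n^3=0$. Then $\Aut(X)$ is amenable.
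\end{theorem}

We first define an action of $\Aut(X)$ with amenable stabilizers, and then we produce almost invariant vectors for it. We may assume that $X$ is non-empty.

It is convenient to center the words. A \textit{word of radius} $m$ of a subshift $Y\subseteq X$ is a word $w=y_{[-m,m]}$ with $y\in Y$. There are $q_Y(m)=p_Y(2m+1)$ of them. We write $[w]_Y=\{y\in Y:y_{[-m,m]}=w\}$, and we say that $w$ \textit{occurs at} $n$ in $y$ if $\sigma^ny\in[w]_Y$.

The \textit{margin} $\mu_Y(w)$ is the largest $k\in\{0,\dots,m\}$ with the following property: all the points of $Y$ that agree with $w$ on $[-(m-k),m-k]$ agree with one another on $[-(m+k),m+k]$. These points then form exactly the set $[w]_Y$.

The \textit{cut} $\cut(Y,w)$ is the set of triples $(y,y',I)$ such that
\begin{itemize}
\item $y,y'\in Y$, and $I\subseteq\Z$ is a non-empty finite interval or a half-line;
\item $y$ and $y'$ agree on $I$;
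\item $w$ occurs in both $y$ and $y'$ at each endpoint of $I$.
\end{itemize}
We also call the empty set a cut. The group $\Aut(X)$ acts on such triples by $\phi(y,y',I)=(\phi y,\phi y',I)$, and hence on sets of triples. For a set of triples $c$, let $U(c)=\{y:(y,y,\{0\})\in c\}$. Then $U(\cut(Y,w))=[w]_Y$, so distinct words of $Y$ of the same radius have distinct cuts.

\begin{lemma}\label{lem:transport}
Let $\phi\in\Aut(X)$ have range $r$, and let $w$ be a word of radius $m$ of a subshift $Y\subseteq X$ with $\mu_Y(w)\ge r$. Then there is a word $w'$ of radius $m$ of $\phi Y$ such that
\[
\phi\,\cut(Y,w)=\cut(\phi Y,w')\quad\text{and}\quad\mu_{\phi Y}(w')\ge\mu_Y(w)-r.
\]
\end{lemma}
\begin{proof}
Let $k=\mu_Y(w)$, fix $y\in[w]_Y$, and put $w'=(\phi y)_{[-m,m]}$. The points of $[w]_Y$ agree up to radius $m+k$, so their images agree up to radius $m+k-r\ge m$. Conversely, if $z\in\phi Y$ agrees with $\phi y$ up to radius $m-k+r\le m$, then $\phi^{-1}z$ agrees with $y$ up to radius $m-k$, and so $z\in\phi[w]_Y$. This shows that $\phi[w]_Y=[w']_{\phi Y}$ and that $\mu_{\phi Y}(w')\ge k-r$.

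If $(x,x',I)\in\cut(Y,w)$, then $x$ and $x'$ agree on the $m$-neighborhood of $I$. As $m\ge r$, their images agree on $I$, and $w'$ occurs in them at the endpoints of $I$. Hence $\phi\,\cut(Y,w)\subseteq\cut(\phi Y,w')$. The same argument for $\phi^{-1}$ gives the other inclusion.
\end{proof}

\begin{lemma}\label{lem:onecut}
The automorphisms of $Y$ that preserve $\cut(Y,w)$ and are trivial on $Y(w)$ form a locally finite group.
\end{lemma}
\begin{proof}
Let $F$ be a finite symmetric set of such automorphisms, all of range $r$. They preserve $[w]_Y$, so they do not change the set of positions at which $w$ occurs in a point. By compactness, there is $D$ such that $y_{[-r,r]}$ is a word of $Y(w)$ whenever $w$ occurs in $y$ at no position of $[-D,D]$. Thus no element of $\langle F\rangle$ changes a coordinate lying at distance more than $D$ from all the occurrences of $w$.

Let $\phi\in F$ and $y\in[w]_Y$. Since $\phi$ preserves the cut, $(\phi y)_{[0,D]}$ is a function of $y_{[0,\infty)}$. By compactness, it is a function of $y_{[0,D']}$ for some $D'\ge D$. We choose $D'$ so that this statement and its mirror image hold for all $\phi\in F$.

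We associate with each $y\in Y$ three kinds of intervals, which we call cells:
\begin{itemize}
\item $[a,b]$, where $a<b$ are consecutive occurrences of $w$ and $b-a\le D+D'$;
\item $[a,a+D']$, where $w$ occurs at $a$ and nowhere in $(a,a+D+D']$;
\item $[a-D',a]$, where $w$ occurs at $a$ and nowhere in $[a-D-D',a)$.
\end{itemize}
The cells cover all the positions within distance $D$ of an occurrence, and $y$ and $\phi y$ have the same cells. Moreover, the word of $\phi y$ on a cell depends only on the kind of the cell and on the word of $y$ on it. For the first kind, this holds because $\phi$ preserves the cut. For the second kind, it follows from the choice of $D'$, since the coordinates in $(a+D,a+D']$ are unchanged. The third kind is symmetric.

This property passes to compositions. Hence every element of $\langle F\rangle$ is determined by three maps between words of length at most $D+D'+1$, and $\langle F\rangle$ is finite.
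\end{proof}

To a finite sequence $\mathbf c=(c_1,\dots,c_T)$ of sets of triples we attach the subshifts
\begin{equation}\label{eq:remainder}
Y_0=X^*,\qquad Y_j=\Big(Y_{j-1}\setminus\bigcup_{n\in\Z}\sigma^nU(c_j)\Big)^*,
\end{equation}
provided that each $c_j$ is empty or of the form $\cut(Y_{j-1},w_j)$. In the first case $Y_j=Y_{j-1}$, and in the second $Y_j=Y_{j-1}(w_j)^*$. We then say that $\mathbf c$ is a \textit{chain} with \textit{remainder} $Y_T$. The chain is \textit{complete} if its remainder is empty. Formula \eqref{eq:remainder} commutes with the action of $\Aut(X)$. So, if $\mathbf c$ and $\phi\mathbf c$ are both chains, the subshifts attached to $\phi\mathbf c$ are the $\phi Y_j$.

\begin{proposition}\label{prop:stabilizer}
The stabilizer in $\Aut(X)$ of a complete chain is amenable.
\end{proposition}
\begin{proof}
We may discard the empty cuts. The stabilizer $H$ preserves each term of the sequence
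\[
X\supseteq Y_0\supseteq Y_0(w_1)\supseteq Y_1\supseteq Y_1(w_2)\supseteq\dots\supseteq Y_T=\emptyset .
\]
The subgroups of $H$ acting trivially on these terms form a finite normal series from the trivial group to $H$. By Lemmas~\ref{lem:aperiodic} and~\ref{lem:onecut}, the successive quotients are locally finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
Let $\mathcal C$ be the union of the $\Aut(X)$-orbits of the complete chains. By Proposition~\ref{prop:stabilizer} and Section~\ref{subsec:gap}, it suffices to find almost invariant unit vectors in $\ell^2(\mathcal C)$.

Since $p_X$ is non-decreasing, there is an infinite set of integers $N$ along which $q_X(N)/N^3\to0$. For a large $N$ in this set and $i\ge0$, put
\[
B_i=\Big(\frac34\Big)^iq_X(N),\qquad k_i=\Big\lfloor\frac N{8(i+1)^2}\Big\rfloor,\qquad m_0=N,\qquad m_{i+1}=m_i-2k_i .
\]
Let $J$ be the least integer with $B_J<1$. Then $J=O(\log N)$ and $m_i\ge N/2$ for all $i$. As $N$ is large, $k_i\ge N/(16(i+1)^2)$ for all $i<J$.

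For $i<J$ and a subshift $Y\subseteq X$, define a finitely supported function $v_{i,Y}$ on sets of triples by
\[
v_{i,Y}(\cut(Y,w))=\max\Big\{0,\min\Big\{1,\frac{2\mu_Y(w)}{k_i}-1\Big\}\Big\}
\]
for each word $w$ of radius $m_i-k_i$ of $Y$, and by $0$ elsewhere. We add some mass at the empty cut and normalize in $\ell^2$:
\[
\tilde v_{i,Y}=v_{i,Y}+\max\big\{0,\sqrt{B_i/2}-\|v_{i,Y}\|\big\}\,\delta_\emptyset,\qquad u_{i,Y}=\frac{\tilde v_{i,Y}}{\|\tilde v_{i,Y}\|}.
\]
The two summands are orthogonal and their norms add up to at least $\sqrt{B_i/2}$. Hence $\|\tilde v_{i,Y}\|^2\ge B_i/4$.

We now draw a random chain, in phases $i=0,\dots,J-1$. Phase $i$ consists of $T_i=\lfloor B_i/k_i\rfloor+1$ steps. At each of these steps, if the current remainder is $Y$, we append the cut $c$ with probability $u_{i,Y}(c)^2$.

\smallskip
\textbf{The random chain is complete.} We claim that, along any outcome of positive probability, the remainder satisfies
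\begin{equation}\label{eq:invariant}
q_Y(m_i)\le B_i
\end{equation}
at all times after the first $i$ phases are finished. This is clear for $i=0$. Assume it for some $i<J$. By Lemma~\ref{lem:aperiodic}, each non-empty cut drawn in phase $i$ lowers $q_Y(m_i)$ by more than $k_i$. Since $T_ik_i>B_i$, the empty cut is drawn at some step of this phase. The remainder $Y$ at that step satisfies $\|v_{i,Y}\|^2<B_i/2$.

Let $e$ be the number of words of radius $m_{i+1}$ of $Y$ that have only one extension to radius $m_i$. Each of them extends to a word of radius $m_i-k_i$ with margin at least $k_i$, so $e\le\|v_{i,Y}\|^2<B_i/2$. All the other words have at least two extensions. Therefore
\[
2q_Y(m_{i+1})\le q_Y(m_i)+e\le\tfrac32B_i=2B_{i+1}.
\]
The remainder can only shrink afterwards, so the claim holds for $i+1$. As $B_J<1$, the final remainder is empty.

Let $\Xi_N(\mathbf c)$ be the square root of the probability of drawing $\mathbf c$. We have shown that $\Xi_N$ is a unit vector of $\ell^2(\mathcal C)$.

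\smallskip
\textbf{One step is almost equivariant.} Let $\phi\in\Aut(X)$ have range $r$, and let $N$ be so large that $k_i\ge6r$ for all $i<J$. Suppose that both $Y$ and $\phi Y$ satisfy \eqref{eq:invariant}. A word with non-zero weight has margin greater than $k_i/2\ge r$. Lemma~\ref{lem:transport} then gives $v_{i,\phi Y}(\phi c)\ge v_{i,Y}(c)-2r/k_i$ for every $c$. The same argument applies to $\phi^{-1}$, so
\[
|v_{i,\phi Y}(\phi c)-v_{i,Y}(c)|\le 2r/k_i .
\]
Each of the two functions has a support of size at most $B_i$. Thus $\|\phi v_{i,Y}-v_{i,\phi Y}\|^2\le8B_ir^2/k_i^2$, and consequently $\|\phi\tilde v_{i,Y}-\tilde v_{i,\phi Y}\|^2\le16B_ir^2/k_i^2$. For non-zero real vectors $a$ and $b$ we have
\[
1-\frac{\langle a,b\rangle}{\|a\|\|b\|}\le\frac{\|a-b\|^2}{2\|a\|\|b\|}.
\]
We conclude that
\begin{equation}\label{eq:onestep}
\sum_cu_{i,Y}(c)\,u_{i,\phi Y}(\phi c)\ge1-\frac{32r^2}{k_i^2}.
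\end{equation}

\smallskip
\textbf{The vectors $\Xi_N$ are almost invariant.} Let $\Xi^{(j)}$ be the square root of the law of the first $j$ cuts, and let $\rho_j=\sum_{\mathbf c}\Xi^{(j)}(\mathbf c)\,\Xi^{(j)}(\phi\mathbf c)$, so that $\rho_0=1$. Suppose that step $j+1$ belongs to phase $i$. If $\mathbf c$ contributes to $\rho_j$, then $\mathbf c$ and $\phi\mathbf c$ are both drawn with positive probability. Their remainders are of the form $Y$ and $\phi Y$, and both satisfy \eqref{eq:invariant}. Summing over the next cut and using \eqref{eq:onestep}, we get $\rho_{j+1}\ge(1-32r^2/k_i^2)\rho_j$. Hence
\begin{align*}
1-\langle\phi\Xi_N,\Xi_N\rangle&\le32r^2\sum_{i<J}\frac{T_i}{k_i^2}\le32r^2\sum_{i<J}\Big(\frac{B_i}{k_i^3}+\frac1{k_i^2}\Big)\\
&\le32r^2\Big(16^3\,\frac{q_X(N)}{N^3}\sum_{i\ge0}\Big(\frac34\Big)^i(i+1)^6+\frac{16^2J^5}{N^2}\Big).
\end{align*}
This tends to $0$ along the chosen values of $N$. The vectors $\Xi_N$ do not depend on $\phi$, so the proof is complete.
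\end{proof}

\section{Non-amenable automorphism groups from semicocycles}\label{sec:construction}

In this section we show that the exponent in Theorem~\ref{thm:amenable} is optimal.

\begin{theorem}\label{thm:nonamenable}
For every $\varepsilon>0$, there is a subshift $X$ such that
\begin{enumerate}
\item $p_X(n)=O(n^{3+\varepsilon})$;
\item $\Aut(X)$ is not amenable;
\item $\Aut(X)$ contains no non-abelian free subgroup.
\end{enumerate}
\end{theorem}

We begin with the construction, and then we take up the three properties in order.

\subsection{The subshift and its complexity}\label{subsec:subshift}
Fix integers $L\ge3$ and $M\ge2$, to be chosen later. Let
\[
\Lambda=\{1,\dots,L-1\}\times\{1,\dots,M\},\qquad\Omega=\{1,\dots,M\}^{\N},
\]
where $\N=\{0,1,\dots\}$. For $\omega\in\Omega$, write $\omega_{<k}=(\omega_0,\dots,\omega_{k-1})$. We define a family of semicocycles over $\Z_L$, indexed by $\Omega$, by
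\[
f(z,\omega)=(z_k,\omega_k),\quad\text{where $k$ is the least index with }z_k\ne0 .
\]

For a subshift $Y\subseteq\Lambda^\Z$, $0\le i<L$ and $1\le t\le M$, let $U_{i,t}$ be the set of sequences $x$ for which there is $y\in Y$ with
\begin{equation}\label{eq:stretch}
x_n=(i+n\bmod L,\ t)\ \text{ if } i+n\notin L\Z,\qquad x_{Lj-i}=y_j\ \text{ for } j\in\Z .
\end{equation}
The shift maps $U_{i,t}$ onto $U_{i+1,t}$, the first index being read modulo $L$. So $R_t(Y)=\bigcup_iU_{i,t}$ and $R(Y)=\bigcup_tR_t(Y)$ are subshifts. At least two of any three consecutive letters of $x$ are given by the first formula in \eqref{eq:stretch}. Hence $(i,t)$ is recovered from $x_{[-1,1]}$ by a majority vote. In particular, the sets $U_{i,t}$ form a clopen partition of $R(Y)$.

The subshifts $W_k=R^k(\Lambda^\Z)$ decrease with $k$, and we put $W=\bigcap_kW_k$. By induction on $k$, a sequence $x$ lies in $W_k$ if and only if there is $(z,\omega)\in\Z_L\times\Omega$ such that $x_n=f(z+n,\omega)$ whenever $z+n\notin L^k\Z_L$. The same induction shows that $z\bmod L^k$ and $\omega_{<k}$ are determined by the restriction of $x$ to any sufficiently long interval. We obtain a continuous surjection
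\[
\pi\colon W\to\Z_L\times\Omega,
\]
which turns $\sigma$ into $(z,\omega)\mapsto(z+1,\omega)$, and whose fibers are
\begin{equation}\label{eq:fibers}
\pi^{-1}(z,\omega)=\{x\in\Lambda^\Z:x_n=f(z+n,\omega)\text{ whenever }z+n\ne0\}.
\end{equation}
If $z\notin\Z$, this fiber is a single Toeplitz sequence. If $z\in\Z$, it has $|\Lambda|$ points, which differ only at the coordinate $-z$. Two points of $W$ lie in the same fiber if and only if they differ at finitely many coordinates. We set $W_\omega=\pi^{-1}(\Z_L\times\{\omega\})$.

Let $\Sigma\subseteq\{0,1,\dots,5\}^\Z$ be the subshift of sequences with at most one non-zero symbol, which we call the \textit{marker}. We write $(n,a)$ for the point with the symbol $a\in\{1,\dots,5\}$ at position $n$, and $\mathbf 0$ for the point with no marker. Our example is
\[
X=W\times\Sigma .
\]
It is the disjoint union of the subshifts $X_\omega=W_\omega\times\Sigma$. As in \cite{GoPe26}, the complexity is small because there is only one discontinuity.

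\begin{proposition}\label{prop:complexity}
We have $p_X(n)=O(n^{2+\log M/\log L})$, and $p_{X_\omega}(n)=O(n^2)$ for every $\omega\in\Omega$. Moreover, if $n\le L^k$, then $\cL_n(X_\omega)$ depends only on $\omega_{<k}$.
\end{proposition}
\begin{proof}
Let $n\le L^k$ and $x\in\pi^{-1}(z,\omega)$. There is at most one $j\in[0,n)$ with $z+j\in L^k\Z_L$. The other letters of $x_{[0,n)}$ depend only on $z\bmod L^k$ and $\omega_{<k}$. Taking $z=-j$ in \eqref{eq:fibers}, we see that every letter is possible at $j$. Hence $\cL_n(W_\omega)$ depends only on $\omega_{<k}$, and
\[
p_{W_\omega}(n)\le|\Lambda|L^k,\qquad p_W(n)\le|\Lambda|L^kM^k .
\]
To conclude, take the least $k$ with $n\le L^k$ and use $p_\Sigma(n)=5n+1$.
\end{proof}

\subsection{Automorphisms moving the marker}
Let $Y\subseteq\Lambda^\Z$ be a non-empty subshift. For $v\in\Z^5$ and for a continuous map $h\colon Y\to\Alt(5)$, define automorphisms $\tau_v$ and $[h]$ of $Y\times\Sigma$ that fix the points $(y,\mathbf 0)$ and satisfy
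\[
\tau_v(y,(n,a))=(y,(n+v_a,a)),\qquad [h](y,(n,a))=\big(y,(n,h(\sigma^ny)(a))\big).
\]
The maps $v\mapsto\tau_v$ and $h\mapsto[h]$ are homomorphisms. For $\gamma\in\Alt(5)$ and a clopen set $U\subseteq Y$, we write $\gamma_U=[h]$, where $h$ equals $\gamma$ on $U$ and is trivial elsewhere. Put
\[
\alpha=(1\,3)(2\,4),\qquad\theta=\tau_{(1,1,0,0,0)},\qquad\beta_U=\theta\alpha_U\theta^{-1}.
\]
Whenever $\sigma^ny\in U$, the involution $\beta_U$ exchanges the markers $(n,3)$ and $(n+1,1)$, and also the markers $(n,4)$ and $(n+1,2)$. It moves nothing else.

Let $\cS(Y)$ be the finite family formed by $\beta_Y$ and the elements $\gamma_{\{y_0\in E\}}$, for $\gamma\in\Alt(5)$ and $E\subseteq\Lambda$. We write $G(Y)=\langle\cS(Y)\rangle$ and $\kappa(Y)=\kappa(\cS(Y))$. We will prove that $\kappa(W)>0$ by following this quantity along the sequence $(W_k)$. The first step is a classical argument \cite{vD90,ElMo13}.

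\begin{lemma}\label{lem:base}
If $\sum_av_a=0$, then $\tau_v$ is given by a word in $\cS(Y)$ whose length depends only on $v$. Moreover, $\kappa(\Lambda^\Z)>0$.
\end{lemma}
\begin{proof}
We have $\beta_Y\alpha_Y=\tau_{(1,1,-1,-1,0)}$, and conjugation by $\gamma_Y$ permutes the coordinates of $v$. The $\Alt(5)$-orbit of $(1,1,-1,-1,0)$ contains $(1,1,-1,0,-1)$. So the subgroup of $\Z^5$ generated by this orbit contains $(0,0,0,1,-1)$, and hence all the vectors with zero sum. This proves the first assertion.

Now let $Y=\Lambda^\Z$, and choose a surjection $(d,e)\colon\Lambda\to\{\pm1\}^2$. The elements
\[
g=[y\mapsto(1\,3\,5)^{d(y_0)}],\qquad g'=\tau_{(1,-1,0,0,0)}\,[y\mapsto(3\,1\,5)^{e(y_0)}]\,\tau_{(1,-1,0,0,0)}^{-1}
\]
belong to $G(Y)$ and have order $3$. Given signs $d_0,e_0,\dots,d_k,e_k$, choose $y$ with $d(y_n)=d_n$ and $e(y_n)=e_n$ for $0\le n\le k$. Over $y$, the element $g^{d_n}$ sends $(n,1)$ to $(n,3)$, and $(g')^{e_n}$ sends $(n,3)$ to $(n+1,1)$. So $(g')^{e_k}g^{d_k}\cdots(g')^{e_0}g^{d_0}$ is not the identity. It follows that $\langle g,g'\rangle\cong\Z/3\Z*\Z/3\Z$, and $G(Y)$ is non-amenable.
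\end{proof}

The generators read a single letter. The next lemma allows us to read three letters. What matters is that the cost does not depend on the size of the alphabet.

\begin{lemma}\label{lem:windows}
There is an integer $C\ge1$, independent of $\Lambda$ and $Y$, with the following property. Let $h\colon Y\to\Alt(5)$ depend only on $y_{[-1,1]}$, and let $g$ be $[h]$ or $\theta[h]\theta^{-1}$. Then $g\in G(Y)$, and every vector $\xi$ in a unitary representation of $G(Y)$ satisfies
\[
\|g\xi-\xi\|\le C\max_{s\in\cS(Y)}\|s\xi-\xi\| .
\]
\end{lemma}
\begin{proof}
Let $\delta$ be the maximum on the right. In this proof, ``bounded'' and $O(\cdot)$ refer to absolute constants.

Let $\gamma$ be a $3$-cycle. The conjugate $\tau_v\gamma_U\tau_v^{-1}$ depends only on the three coordinates of $v$ in the support of $\gamma$. We can modify another coordinate to make the sum zero. By Lemma~\ref{lem:base}, conjugating $\gamma_U$ by $\theta$ or by $\tau_{\pm(1,1,1,1,1)}$ thus amounts to conjugating it by an element of $G(Y)$ of bounded length. In the second case the result is $\gamma_{\sigma^{\pm1}U}$.

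Since the $3$-cycles generate $\Alt(5)$, the elements $\gamma_{\{y_j\in E\}}$ have bounded length for all $\gamma\in\Alt(5)$, $|j|\le1$ and $E\subseteq\Lambda$. The group $\Alt(5)$ is perfect, and the commutator of $\gamma_U$ and $\gamma'_V$ is $(\gamma\gamma'\gamma^{-1}\gamma'^{-1})_{U\cap V}$. So $\gamma_U$ has bounded length whenever $U=\{y:y_{[-1,1]}\in E_1\times E_2\times E_3\}$.

Fix a $3$-cycle $\gamma$ again. Let $V$ be the additive group of functions $\varphi\colon\Lambda^3\to\Z/3\Z$. It is generated by the indicators of product sets, so $\varphi\mapsto[y\mapsto\gamma^{\varphi(y_{[-1,1]})}]$ is a homomorphism from $V$ to $G(Y)$. Let $\varphi$ be the indicator of $E_1\times E_2\times E_3$, where the $E_j$ are independent uniformly random subsets of $\Lambda$.

A non-zero linear form over $\Z/3\Z$ is non-zero at a uniformly random $\{0,1\}$-vector with probability at least $1/2$. Applying this three times, we see that every non-trivial character $\chi$ of $V$ satisfies $\chi(\varphi)\ne1$ with probability at least $1/8$. In that case $|\chi(\varphi)-1|^2=3$. Decomposing $\xi$ according to the characters of $V$, we get
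\[
\tfrac38\|\xi-P_V\xi\|^2\le\mathbb E\,\|\varphi\xi-\xi\|^2=O(\delta^2).
\]
By \eqref{eq:projection}, $\|\gamma_U\xi-\xi\|=O(\delta)$ for every set $U$ determined by $y_{[-1,1]}$. By the remark on conjugation, the same holds for $\theta\gamma_U\theta^{-1}$. Finally, $[h]$ is a product of a bounded number of elements $\gamma_U$, where $\gamma$ is a $3$-cycle and $U$ is a level set of $h$.
\end{proof}

\subsection{Renormalization of the spectral gap}
We now compare the gaps of $Y$ and $R(Y)$.

\begin{proposition}\label{prop:renormalization}
For every non-empty subshift $Y\subseteq\Lambda^\Z$,
\[
\kappa(R(Y))^2\ge\frac1{6C^2}\min\Big\{1,\frac{M\kappa(Y)^2}{64L}\Big\}.
\]
\end{proposition}
\begin{proof}
Let $H_t=\Aut(R_t(Y)\times\Sigma)$. The product $H=\prod_tH_t$ is a subgroup of $\Aut(R(Y)\times\Sigma)$ containing $G(R(Y))$.

Let $A_{i,t}\leqslant H_t$ be the finite group of the elements $[h]$ such that $h$ is trivial outside $U_{i,t}$ and depends only on $x_0$ on $U_{i,t}$. Let $B_{i,t}\leqslant H_t$ be the group generated by the involution $\beta_{U_{i,t}}$. The groups $A_{i,t}$ commute with each other, and so do the groups $B_{i,t}$. If $j\notin\{i-1,i\}$, then $A_{i,t}$ and $B_{j,t}$ have disjoint supports, so they commute as well. Put
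\[
A_t=\prod_iA_{i,t},\qquad B_t=\prod_iB_{i,t},\qquad A=\prod_tA_t,\qquad B=\prod_tB_t .
\]

\textbf{The loss from stretching.} Fix $t$. We claim that, on $\ell^2(H_t)$,
\begin{equation}\label{eq:onetype}
\|P_{B_t}P_{A_t}\|^2\le\Big(1+\frac{\kappa(Y)^2}{32L}\Big)^{-1}.
\end{equation}

There is an injective homomorphism $\iota\colon G(Y)\to H_t$, defined as follows. Let $x$, $i$ and $y$ be as in \eqref{eq:stretch}. If $g$ sends the marker $(j,a)$ to $(j',a')$ over $y$, then $\iota(g)$ sends $(Lj-i,a)$ to $(Lj'-i,a')$ over $x$. The other markers are fixed. We have $\iota(\gamma_{\{y_0\in E\}})\in A_{0,t}$.

To express $\iota(\beta_Y)$, write $a_i=\alpha_{U_{i,t}}\in A_{i,t}$ and $b_i=\beta_{U_{i,t}}$, and let $g=b_{L-1}a_{L-1}\cdots b_1a_1$. Suppose that $\sigma^nx\in U_{0,t}$. Over $x$, the element $g$ fixes $(n,3)$ and $(n,4)$. It sends $(n+1,1)$ to $(n+L,1)$, and $(n+1,2)$ to $(n+L,2)$. Consequently $\iota(\beta_Y)=gb_0g^{-1}$.

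Let $\eta\in\ell^2(H_t)$ be an $A_t$-invariant unit vector. Put $\zeta=P_{B_t}\eta$ and $\delta_i=\|\zeta-P_{A_{i,t}}\zeta\|$. By \eqref{eq:projection}, every element of $A_{i,t}$ moves $\zeta$ by at most $2\delta_i$, while each $b_i$ fixes $\zeta$. So every element of $\iota(\cS(Y))$ moves $\zeta$ by at most $4\sum_i\delta_i$. Since $\kappa(\iota(\cS(Y)))=\kappa(Y)$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:detect} give
\[
\kappa(Y)^2\|\zeta\|^2\le16L\sum_i\delta_i^2\le32L(1-\|\zeta\|^2).
\]
This proves \eqref{eq:onetype}.

\smallskip
\textbf{The gain from taking $M$ copies.} We have $\ell^2(H)=\bigotimes_t\ell^2(H_t)$ and $P_BP_A=\bigotimes_tP_{B_t}P_{A_t}$. Put $\lambda=M\kappa(Y)^2/(64L)$. By \eqref{eq:onetype} and Bernoulli's inequality,
\[
\|P_BP_A\|\le\Big(1+\frac{\kappa(Y)^2}{32L}\Big)^{-M/2}\le\frac1{1+\lambda}.
\]

Let $\xi\in\ell^2(H)$ be a unit vector that every element of $\cS(R(Y))$ moves by at most $\delta$. The sets $U_{i,t}$ are determined by $x_{[-1,1]}$, so Lemma~\ref{lem:windows} applies to all the elements of $A$ and of $B$. By \eqref{eq:projection}, the vectors $\xi_A=\xi-P_A\xi$ and $\xi_B=\xi-P_B\xi$ have norm at most $C\delta$. Therefore
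\[
\frac1{1+\lambda}\ge|\langle P_A\xi,P_B\xi\rangle|=\big|1-\|\xi_A\|^2-\|\xi_B\|^2+\langle\xi_A,\xi_B\rangle\big|\ge1-3C^2\delta^2 .
\]
Hence $3C^2\delta^2\ge\lambda/(1+\lambda)\ge\frac12\min\{1,\lambda\}$, as required.
\end{proof}

\begin{corollary}\label{cor:gap}
If $M\ge384\,C^2L$, then the subgroup $G(W)$ of $\Aut(X)$ is non-amenable.
\end{corollary}
\begin{proof}
Let $\kappa_0=\min\{\kappa(\Lambda^\Z),1/(\sqrt6\,C)\}$, which is positive by Lemma~\ref{lem:base}. By Proposition~\ref{prop:renormalization} and induction, $\kappa(W_k)\ge\kappa_0$ for all $k$.

Restriction gives epimorphisms $G(W_k)\to G(W)$ that respect the generating families. A word in the generators defines an automorphism of $\Lambda^\Z\times\Sigma$, of some range $r$. By compactness, $\cL_{2r+1}(W_k)=\cL_{2r+1}(W)$ for large $k$. So a word that is trivial in $G(W)$ is trivial in $G(W_k)$ for large $k$. It follows that $G(W_k)\to G(W)$ is injective on the ball of any given radius, once $k$ is large enough.

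A finitely supported unit vector of $\ell^2(G(W))$ can therefore be lifted to a unit vector of some $\ell^2(G(W_k))$ that each generator moves by the same amount. Such vectors are dense in the unit sphere, so $\kappa(W)\ge\kappa_0>0$.
\end{proof}

\subsection{Control on the whole automorphism group}
It remains to exclude free subgroups from $\Aut(X)$. Following \cite{GoPe26}, we use that an automorphism must preserve the cardinality of the fibers of $\pi$, and hence the orbit of the discontinuity point.

\begin{proposition}\label{prop:types}
There is a homomorphism $\phi\mapsto\bar\phi$ from $\Aut(X)$ to $\Homeo(\Omega)$ such that $\phi(X_\omega)=X_{\bar\phi(\omega)}$ for all $\omega$. Its image is locally finite.
\end{proposition}
\begin{proof}
The Toeplitz sequences are dense in $W$. Indeed, let $x\in\pi^{-1}(0,\omega)$ with $x_0=(i,t)$. Choose $z\notin\Z$ with $z\equiv iL^k\bmod L^{k+1}$, and let $\omega'$ be obtained from $\omega$ by setting $\omega'_k=t$. The point over $(z,\omega')$ agrees with $x$ on $(-L^k,L^k)$.

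A point of $X$ with a marker is not recurrent. So $W\times\{\mathbf 0\}$ is the closure of the set of recurrent points, and every $\phi\in\Aut(X)$ restricts to an automorphism $\phi_0$ of $W$. Let $r$ be a range of $\phi$.

The maps $\phi_0^{\pm1}$ preserve the relation of differing at finitely many coordinates, so $\phi_0$ permutes the fibers of $\pi$. It induces a homeomorphism $\hat\phi$ of $\Z_L\times\Omega$ that commutes with $(z,\omega)\mapsto(z+1,\omega)$ and preserves the cardinality of the fibers. By \eqref{eq:fibers}, we have $\hat\phi(0,\omega)=(c(\omega),\bar\phi(\omega))$ with $c(\omega)\in\Z$. The images of two points that differ only at $0$ can differ only in $[-r,r]$, so $|c(\omega)|\le r$. Being continuous, $c$ is locally constant. By density of $\Z$ in $\Z_L$,
\[
\hat\phi(z,\omega)=(z+c(\omega),\bar\phi(\omega))\quad\text{for all }(z,\omega).
\]
In particular, $\phi\mapsto\bar\phi$ is a homomorphism. For $(x,s)\in X$, the points $\phi(x,s)$ and $\phi(x,\mathbf 0)$ differ at finitely many coordinates. Hence $\phi(X_\omega)\subseteq X_{\bar\phi(\omega)}$, and equality follows by considering $\phi^{-1}$.

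Choose $n$ such that $L^n>2r$ and $c(\omega)$ depends only on $\omega_{<n}$. Let $k\ge n$ and $x\in\pi^{-1}(L^k,\omega)$. Then $x_0=(1,\omega_k)$, while for $0<|j|\le2r$ the letter $x_j=f(j,\omega)$ depends only on $\omega_{<n}$. The letter of $\phi_0x$ at position $-c(\omega)$ is $f(L^k,\bar\phi(\omega))=(1,\bar\phi(\omega)_k)$, and it is determined by $c(\omega)$ and $x_{[-2r,2r]}$. So there is a function $F$, independent of $k$, such that
\begin{equation}\label{eq:tail}
\bar\phi(\omega)_k=F(\omega_{<n},\omega_k)\quad\text{for all }k\ge n .
\end{equation}
By continuity, $\bar\phi(\omega)_{<n}$ depends on finitely many coordinates of $\omega$. It follows that, for all sufficiently large $n$, a relation of the form \eqref{eq:tail} holds and $\bar\phi(\omega)_{<n}$ depends only on $\omega_{<n}$. For a fixed $n$, the self-maps of $\Omega$ with these two properties form a finite set that is closed under composition. Hence finitely many maps $\bar\phi$ always generate a finite group.
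\end{proof}

The last step is a compactness argument, similar to the one of Nekrashevych for groups acting on rooted trees \cite{Ne10}.

\begin{proof}[Proof of Theorem~\ref{thm:nonamenable}]
Let $K=384\,C^2$. Choose $L\ge3$ with $\log K/\log L\le\varepsilon$, and put $M=KL$. Then (1) follows from Proposition~\ref{prop:complexity}, and (2) from Corollary~\ref{cor:gap}.

Suppose that $\Gamma\leqslant\Aut(X)$ is a finitely generated non-abelian free group. By Proposition~\ref{prop:types}, after passing to a subgroup of finite index, we may assume that $\Gamma$ preserves every $X_\omega$. The complexity of $X_\omega$ is $O(n^2)$, so $\Aut(X_\omega)$ is amenable by Theorem~\ref{thm:amenable}. Hence some non-trivial $g_\omega\in\Gamma$ acts trivially on $X_\omega$. Let $r$ be a range of $g_\omega$. By Proposition~\ref{prop:complexity}, $\cL_{2r+1}(X_{\omega'})=\cL_{2r+1}(X_\omega)$ for all $\omega'$ in a neighborhood $V_\omega$ of $\omega$. So $g_\omega$ acts trivially on $X_{\omega'}$ for all $\omega'\in V_\omega$.

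Cover $\Omega$ by finitely many such neighborhoods $V_1,\dots,V_s$. Let $N_j$ be the kernel of the action of $\Gamma$ on $\bigcup_{\omega\in V_j}X_\omega$. The $N_j$ are non-trivial normal subgroups of $\Gamma$, and their intersection is trivial.

However, two non-trivial normal subgroups of a non-abelian free group always intersect non-trivially. Otherwise they would commute, whereas centralizers of non-trivial elements are cyclic and non-trivial normal subgroups are not. By induction the same holds for finitely many of them. This contradiction proves (3).
\end{proof}

\section{Applications}\label{sec:applications}

We first return to the questions of Cyr and Kra, and then we give classes of subshifts to which Theorem~\ref{thm:amenable} applies.

\subsection{Zero entropy and the critical exponent}
A subshift of polynomial complexity has zero entropy. So Theorem~\ref{thm:nonamenable} refutes both statements from \cite{CyKr20} recalled in the introduction.

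\begin{corollary}
There is a subshift of zero entropy whose automorphism group is not amenable and contains no non-abelian free subgroup.
\end{corollary}

Theorems~\ref{thm:amenable} and~\ref{thm:nonamenable} together locate the transition.

\begin{corollary}
The infimum of the exponents $d$ for which some subshift with $p_X(n)=O(n^d)$ has a non-amenable automorphism group is equal to $3$.
\end{corollary}

\begin{remark}
Our results do not decide whether $p_X(n)=O(n^3)$ implies amenability. We also note that the subshifts of Theorem~\ref{thm:nonamenable} are not transitive. At polynomial complexity, a minimal example is ruled out by \cite{CyKr16}.
\end{remark}

\subsection{Substitutive subshifts and products}
For a substitution $\varsigma$ on a finite alphabet, let $X_\varsigma$ be the set of sequences all of whose words occur in some $\varsigma^n(a)$, where $a$ is a letter and $n\ge0$. We do not assume that $\varsigma$ is primitive.

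\begin{corollary}\label{cor:substitution}
The group $\Aut(X)$ is amenable in each of the following cases:
\begin{enumerate}
\item $X$ is a subshift factor of $X_\varsigma$, for some substitution $\varsigma$;
\item $X$ is a subshift contained in $X_1\times X_2$, where $p_{X_1}(n)=O(n)$ and $p_{X_2}(n)=o(n^2)$.
\end{enumerate}
\end{corollary}
\begin{proof}
By \cite{EhLeRo75}, for each letter $a$ the words $\varsigma^k(a)$, $k\ge0$, contain $O(n^2)$ distinct subwords of length $n$. So $X_\varsigma$ and its subshift factors have complexity $O(n^2)$. In the second case, $p_X(n)\le p_{X_1}(n)p_{X_2}(n)=o(n^3)$. Theorem~\ref{thm:amenable} applies in both cases.
\end{proof}

\end{document}
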